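# An $n^{\Theta(\sqrt n)}$ Bound for Monotonicity Testing of Vector-Valued Functions over the Hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** A function $f:\{0,1\}^n\to\{0,1\}^m$ is monotone if each of its $m$ output bits is monotone. We show that for every constant $\varepsilon\in(0,1)$, and every $m$ above a fixed polynomial in $n$, distinguishing monotone functions from $\varepsilon$-far ones takes $\min\{m,n^{\sqrt n}\}^{\Theta(1)}$ queries. The lower bound holds for adaptive, two-sided testers. The same construction settles the quantitative form of a routing problem of Lehman and Ron. There are disjoint source-sink pairs in the directed hypercube of which only a $2^{-\Theta(n)}$ fraction can be joined by edge-disjoint paths. The previous best bound on this fraction was about $n^{-1/2}$.

## 1. Introduction

Monotonicity over the hypercube is among the oldest problems in property testing, and nearly all work on it assumes that function values are totally ordered. We study what happens when they are not. For binary vectors of equal length, write $x\preceq y$ if $x_i\le y_i$ for every $i$. A function $f:\{0,1\}^n\to\{0,1\}^m$ is *monotone* if $x\preceq y$ implies $f(x)\preceq f(y)$. A pair $x\prec y$ for which this fails is *violated*.

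The function is *$\varepsilon$-far* if it differs from every monotone function on at least $\varepsilon2^n$ points. A *tester* queries $f$, receiving the whole vector $f(x)$ for each query $x$. It must accept monotone functions and reject $\varepsilon$-far ones, each with probability at least $2/3$. It is *one-sided* if it never rejects a monotone function, and *non-adaptive* if it chooses all queries in advance.

For $m=1$, Goldreich et al. [GGLRS] showed that checking $O(n/\varepsilon)$ random edges suffices. This is the *edge tester*. Chakrabarty and Seshadhri [CS1] broke the linear barrier with their *path tester*. The complexity for small constant $\varepsilon$ is now known to be $n^{1/2\pm o(1)}$ [KMS, CCCPS]. For an arbitrary totally ordered range it is $\Theta(n)$ [CS2, BBM]. For partially ordered ranges we know of no better lower bound against general testers than this $\Omega(n)$. (Milionis and Pires [MP] test a different property of vector-valued functions, in which output $i$ need only be monotone in input $i$.)

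One classical approach would handle every $m$ at once. Call a set of pairs $s\prec t$ with distinct endpoints a *matching*. Let $\mu(n)$ be the largest number such that, in every matching, a $\mu(n)$ fraction of the pairs can be joined by edge-disjoint directed paths. A far function has a large matching of violated pairs, and a directed path joining such a pair contains a violated edge. So the edge tester needs only $O(n/(\varepsilon\mu(n)))$ queries, whatever $m$ is. Lehman and Ron [LR] asked whether $\mu(n)=1$. Briët et al. [BCGM] showed that $\mu(n)$ is at most roughly $n^{-1/2}$. This left open whether $\mu(n)\ge1/\mathrm{poly}(n)$, and whether any tester has polynomial complexity independent of $m$. We answer both questions in the negative, with bounds that are tight up to the constant in the exponent.

**Theorem 1.1.** *Fix $\varepsilon\in(0,1)$. There are constants $c_1,c_2>0$ such that, for large $n$ and all $m\ge n^{c_1}$, every monotonicity tester for $f:\{0,1\}^n\to\{0,1\}^m$ makes at least $\min\{m,n^{\sqrt n}\}^{c_2}$ queries, even if it is adaptive and two-sided. Conversely, there is a one-sided, non-adaptive tester making $\min\{O(mn),\,n^{O(\sqrt n)}\}$ queries.*

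Let $\mu_\alpha(n)$ be defined like $\mu(n)$, but only over matchings that cover at least $\alpha2^n$ points.

**Theorem 1.2.** *We have $\mu(n)=2^{-\Theta(n)}$. For every constant $\alpha\in(0,1)$, we have $\mu_\alpha(n)=n^{-\Theta(\sqrt n)}$.*

A similar jump occurs for the Lipschitz property, whose testing was introduced by Jha and Raskhodnikova [JR]. A function is *$L$-Lipschitz* if it stretches Hamming distances by a factor of at most $L$. For real-valued functions, $O(n/\varepsilon)$ queries suffice [CS2].

**Theorem 1.3.** *Fix $\eta\in(0,1)$, let $m=8^n$, and give $\mathbb R^m$ the $\ell_\infty$ norm. It takes $2^{\Omega(n)}$ queries to distinguish $1$-Lipschitz functions $f:\{0,1\}^n\to\mathbb R^m$ from those that are $1/2$-far from every $(2-\eta)$-Lipschitz function.*

**Remark 1 (Other ranges).** Our hard functions are far from monotone because of violated pairs. The lower bound of Theorem 1.1 therefore holds for every range that contains $\{0,1\}^m$ as a subposet, such as $\mathbb R^m$.

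### 1.1. Main Ideas

Our starting point is the idea behind the path tester of [CS1]. That tester compares the two ends of a long directed random walk, exploiting the fact that one violated edge can cause many distant violations. Its analysis shows that if a $\sigma$ fraction of the cube is colored blue, then both ends of the walk are blue with probability about $\sigma^2$.

We use this idea to build hard functions. We *plant* violations on a sample of the path tester's pairs, and color blue the points that some repair of the function leaves unchanged. No planted pair can have two blue ends, so few points are blue, and the function is far from monotone. We prove this in §2.1.

The difficulty is to make all the planted pairs depend on a tiny, hidden set of violated edges. Here is a small example. Take two blocks of $2^k$ coordinates, each indexed by $\mathbb F_2^k$. The *syndrome* of a block is the sum of the indices of its ones, and a single flip changes it to any value we like. Pair a point having syndromes $(u,v)$ with the point, two flips away, having syndromes $(v,u)$. This is a permutation of the cube. Both shortest paths between partners pass through a point whose two syndromes are equal, and such points form only a $2^{-k}$ fraction of the cube.

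Now take $d$ blocks, and exchange syndrome bits among them at random. Halfway along a shortest path, half the blocks hold their old syndromes and half hold their new ones. Whichever half the path has chosen, about $kd/4$ bits appear twice. So every shortest path meets a set of density $2^{-\Omega(kd)}$. We can afford $k=\lfloor\log_2(n/d)\rfloor$.

Only a $2^{-d}$ fraction of the pairs of one such permutation go upward in the cube. We therefore use $2^{O(d)}\mathrm{poly}(n)$ independent permutations. This is enough to imitate the path tester's distribution, and it costs little against a gain of $n^{\Omega(d)}$. In §2.2 we encode the planted pairs in a function whose values reveal almost nothing about them.

Several ingredients have precedents. Steering a block by its Hamming-code syndrome is a standard device, and codes also underlie the examples of [BCGM]. Permuting address bits is the textbook way to congest one *fixed* order of flipping coordinates (see [Lei]), whereas we must defeat all orders. The testing lower bound closest in spirit is the $2^{\Omega(\sqrt n)}$ bound of Palit and Yoshida [PY] for submodularity. They hide violations behind block parities and a random table that must be read from both sides.

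### 1.2. Routing and isoperimetry on the hypercube

The directed isoperimetric theorems of [GGLRS, CS1, KMS] say that a Boolean function far from monotone has many violated edges. The proof in [CS1] starts with a matching of violated pairs and repeatedly exchanges partners. The Lehman–Ron theorem [LR] and its extensions [CS3] also allow such exchanges. They are harmless for Boolean functions, where any $1$ below any $0$ is a violation.

For vector-valued functions, the two ends of a pair must disagree in the same output bit, so partners cannot be exchanged. Theorem 1.1 shows that no other argument can take the place of these exchanges. For large $m$, some $\varepsilon$-far functions violate only an $n^{-\Omega(\sqrt n)}$ fraction of the edges, since otherwise the edge tester would contradict the theorem.

The undirected cube has the same obstruction. With paths of unrestricted length, every permutation can be routed with constant edge congestion [GT]. Szymanski [Szy] conjectured that edge-disjoint shortest paths always exist when edges may be used once in each direction. Lubiw [Lub] refuted this, and [BCGM] showed that $n^{1/2-\eta}$ rounds of such paths may not suffice. We show that the congestion can be exponential, even for paths of nearly twice the shortest length.

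**Theorem 1.4.** *Fix $\eta\in(0,1)$. There are a permutation $\pi$ of $\{0,1\}^n$ and a set $C$ of $2^{n-\Omega(n)}$ points such that, for every $s$, each path from $s$ to $\pi(s)$ of length at most $2-\eta$ times their distance meets $C$. Any routing of $\pi$ along such paths has vertex and edge congestion $2^{\Omega(n)}$.*

## 2. The Construction and its Analysis

We write $|x|$ for the number of ones in $x$, $\|x-y\|$ for Hamming distance, and $L_i=\{x:|x|=i\}$ for the $i$th layer. The *length* of a pair is the distance between its ends. At most $(n+1)^\ell$ points lie within distance $\ell$ of a given point. Throughout, $n$ is sufficiently large in terms of the fixed constants.

The following procedure takes an integer $1\le d\le n/2$ and outputs a map $\pi:\{0,1\}^n\to\{0,1\}^n$. Its random choices are uniform and independent.

> **scatter$(d)$.** Let $k=\lfloor\log_2(n/d)\rfloor$.
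>
> 1. Pick an injection $\iota:[d]\times\mathbb F_2^k\to[n]$. *Block* $i$ consists of the coordinates $\iota(i,u)$ for $u\in\mathbb F_2^k$. Let $h(x)\in\mathbb F_2^{d\times k}$ be the matrix whose $i$th row is $\sum_u x_{\iota(i,u)}\,u$.
> 2. Pick permutations $\rho_1,\dots,\rho_k$ of $[d]$ and a matrix $\tau\in\mathbb F_2^{d\times k}$. Define a bijection $\Gamma$ of $\mathbb F_2^{d\times k}$ by $\Gamma(H)_{\rho_b(i),b}=H_{i,b}+\tau_{\rho_b(i),b}$.
> 3. For a point $s$, let $u_1,\dots,u_d$ be the rows of $U(s)=h(s)+\Gamma(h(s))$. Obtain $\pi(s)$ from $s$ by flipping the coordinates $\iota(1,u_1),\dots,\iota(d,u_d)$.

We first record its basic properties.

**Proposition 2.1.** *(a) The map $\pi$ is a permutation, with $h(\pi(s))=\Gamma(h(s))$ and $\|s-\pi(s)\|=d$ for all $s$. (b) For each fixed $s$, the point $\pi(s)$ is uniform among the points at distance $d$ from $s$.*

*Proof.* Flipping $\iota(i,u)$ adds $u$ to row $i$ of $h$ and changes no other row. Hence $h(\pi(s))=h(s)+U(s)=\Gamma(h(s))$. Since $\Gamma$ is a bijection, $\pi(s)$ determines $h(s)$, then $U(s)$, and then $s$. Exactly one coordinate is flipped in each block.

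For (b), condition on $\iota$ and the $\rho_b$. Then $U(s)$ is $\tau$ plus a fixed matrix, so it is uniform. Thus $U(s)$ is independent of $\iota$. Given $U(s)$, the injection $\iota$ sends the $d$ distinct elements $(i,u_i)$ to a uniform $d$-subset of $[n]$. ∎

For $\delta\in(0,1)$, say that $\pi$ *$\delta$-links* $x$ to $y$ if some point $s$ satisfies
$$\|s-x\|\le(1-\delta)d\qquad\text{and}\qquad\|\pi(s)-y\|\le(1-\delta)d .$$
All four theorems rest on the following lemma.

**Lemma 2.2.** *For all points $x,y$, possibly equal, the probability that $\pi$ $\delta$-links $x$ to $y$ is at most $4^d e^{-\delta^2kd/2}$.*

We postpone the proof to §2.5.

We now fix parameters. Let $\sigma\in(0,1)$ be a constant, $\kappa=\sqrt{\ln(4/\sigma)}$ and $K=\lceil24\kappa/\sigma\rceil$. Let $r$ be an integer with $3000\le r\le\sigma\sqrt n/8$, and put $D=Kr=O(\sqrt n)$. All estimates below are uniform in $r$.

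For each integer $d\in[r,D]$, run scatter$(d)$ independently $N_d=9^dn^6$ times. Index all the runs by a set $\mathcal A$, so that run $a$ has parameter $d_a$ and output $\pi_a$. The set $\mathcal A$ and the numbers $d_a$ are not random, and $|\mathcal A|\le n^D$. A pair $(s,\pi_a(s))$ is *planted* if $s\prec\pi_a(s)$.

In every run $k\ge\frac13\log_2n$. For $\delta=1/3$, the bound of Lemma 2.2 is therefore at most $4^dn^{-d/38}$. Each of $36^d$ and $n^6$ is at most $n^{d/500}$ when $d\ge r$. Summing a geometric series gives, for all $x,y$,
$$\Pr\big[\text{some }\pi_a\ \tfrac13\text{-links }x\text{ to }y\big]\le\sum_{d\ge r}36^d\,n^{6-d/38}\le n^{-r/50}.\tag{2.1}$$

### 2.1. Every blue set holds a planted pair

Let $B$ be a set of at least $\sigma2^n$ points, which we call blue. Pick $s$ uniformly, and pick $t$ uniformly among the points at distance $d$ from $s$. Let $\beta_d(B)$ be the probability that $s\prec t$ and both points are blue. The next lemma adapts the blue-to-blue lemma of [CS1, §2.1]. We need a version that controls the length of the pair from both sides.

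**Lemma 2.3.** *There is an integer $d\in[r,D]$ with $\beta_d(B)\ge3^{-d}n^{-2}$.*

*Proof.* Call $L_i$ a *middle layer* if $|i-n/2|\le\kappa\sqrt n$. There are at most $3\kappa\sqrt n$ middle layers. By Hoeffding's inequality, they contain all but $2e^{-2\kappa^2}2^n\le\sigma2^n/2$ points. By Stirling's formula, each satisfies $c_\sigma2^n/\sqrt n\le|L_i|\le2^n/\sqrt n$ for a constant $c_\sigma>0$.

Let $p_0\prec p_1\prec\dots\prec p_n$ be a uniformly random directed path from $0^n$ to $1^n$. Each $p_i$ is uniform in $L_i$. So the expected number of blue points of the path in the middle layers is at least $\sigma\sqrt n/2$.

Split the middle layers into windows of at most $D$ consecutive layers. The number of windows needed is at most
$$\frac{3\kappa\sqrt n}{Kr}+1\le\frac{\sigma\sqrt n}{4r}.$$
Hence, for some window, the number $Y$ of blue points of the path in that window has $\mathbf E[Y]\ge2r$. Since $Y\le Kr$, we have $\mathbf E[Y]\le r+Kr\Pr[Y>r]$, and so $\Pr[Y>r]\ge1/K$.

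When $Y>r$, two of these blue points are at least $r$ layers apart. The window has at most $D^2\le K^2n$ pairs of layers. So there are middle layers $i<j$, with $d=j-i\in[r,D]$, such that $p_i$ and $p_j$ are both blue with probability at least $1/(K^3n)$.

The pair $(p_i,p_j)$ is uniform among the $|L_i|\binom{n-i}{d}$ comparable pairs between these layers. Also $\binom{n-i}{d}/\binom nd\ge((n-j)/n)^d\ge3^{-d}$. Therefore
$$\beta_d(B)\ge\frac1{K^3n}\cdot\frac{|L_i|\binom{n-i}{d}}{2^n\binom nd}\ge\frac{c_\sigma3^{-d}}{K^3n^{3/2}}\ge3^{-d}n^{-2}.\qquad∎$$

We need the planted pairs to inherit this property for all blue sets simultaneously. There are too many sets for a direct union bound, so we use a standard sparsification argument based on the matrix Bernstein inequality. Matrix norms are spectral norms.

**Theorem 2.4** (Tropp [Tro, Theorem 1.6]). *Let $Z_1,\dots,Z_N$ be independent random real $p\times p$ matrices with $\mathbf E Z_j=0$ and $\|Z_j\|\le R$. Let $v=\max\{\|\sum_j\mathbf E Z_jZ_j^T\|,\|\sum_j\mathbf E Z_j^TZ_j\|\}$. Then, for $t\ge0$,*
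$$\Pr\Big[\Big\|\sum_jZ_j\Big\|\ge t\Big]\le2p\exp\Big(-\frac{t^2/2}{v+Rt/3}\Big).$$

**Lemma 2.5.** *With probability $1-o(1)$, every set of at least $\sigma2^n$ points contains both ends of a planted pair.*

*Proof.* Let $V_a$ be the $2^n\times2^n$ matrix with $V_a(s,t)=1$ if $t=\pi_a(s)\succ s$, and zeros elsewhere. It has at most one $1$ in each row and column, so $\|V_a\|\le1$.

Fix $d\in[r,D]$. Let $\bar V_d$ be the average of the $N_d$ matrices with $d_a=d$, and let $W_d$ be their common expectation. By Proposition 2.1(b), $\mathbf 1_B^TW_d\mathbf 1_B=2^n\beta_d(B)$ for every $B$.

Put $\theta_d=3^{-d}n^{-2}$, so that $\theta_d^2N_d=n^2$. Apply Theorem 2.4 to the matrices $V_a-W_d$, with $R=2$, $v\le4N_d$ and $t=\theta_dN_d$. This gives
$$\Pr\big[\|\bar V_d-W_d\|\ge\theta_d\big]\le2^{n+1}e^{-n^2/10}.$$
So with probability $1-o(1)$, we have $\|\bar V_d-W_d\|<\theta_d$ for all $d\in[r,D]$.

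Assume this holds. Given $B$ with $|B|\ge\sigma2^n$, take $d$ from Lemma 2.3. Then
$$\mathbf 1_B^T\bar V_d\mathbf 1_B>2^n\beta_d(B)-\theta_d|B|\ge0,$$
so some planted pair lies in $B$. ∎

### 2.2. Planted pairs are hard to find

Let $M=n^{9D}$. For each $a\in\mathcal A$ and each point $z$, we place two *tags* at $z$: a lower tag $\lambda(a,z)\in[M]$ and an upper tag $\nu(a,z)\in[M]\cup\{\bot\}$.

The tags define a function $f$ with one output bit for each triple $(a,i,w)$, where $a\in\mathcal A$, $0\le i\le n$ and $w\in[M]$. Write $d=d_a$.

- If $|x|\le i+d/2$, then $f_{a,i,w}(x)=1$ exactly when some $s\in L_i$ has $s\preceq x$ and $\lambda(a,s)=w$.
- If $|x|>i+d/2$, then $f_{a,i,w}(x)=0$ exactly when some $t\in L_{i+d}$ has $t\succeq x$ and $\nu(a,t)=w$.

Here $L_j$ is empty for $j>n$. There are at most $n^{11D}$ output bits. The value $f(x)$ depends only on the tags at positions $(a,z)$ with $\|z-x\|\le d_a/2$.

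A *clash* is a triple $(a,s,t)$ with $s\prec t$, $\|s-t\|=d_a$ and $\lambda(a,s)=\nu(a,t)$.

**Proposition 2.6.** *If $(a,s,t)$ is a clash, then $(s,t)$ is violated. If there is no clash, then $f$ is monotone.*

*Proof.* For a clash, the output bit $(a,|s|,\lambda(a,s))$ is $1$ at $s$ and $0$ at $t$.

Conversely, suppose $x\prec y$, $f_{a,i,w}(x)=1$ and $f_{a,i,w}(y)=0$. Each of the two rules is monotone on its own region, so $|x|\le i+d_a/2<|y|$. The rules then supply points $s\preceq x\prec y\preceq t$ that form a clash. ∎

We use three distributions on tags, and hence on functions.

- $\mathcal D_0$: all tags are independent and uniform in $[M]$.
- $\mathcal D_{\rm yes}$: draw from $\mathcal D_0$, then replace every upper tag that belongs to a clash by $\bot$.
- $\mathcal D_{\rm no}$: draw the permutations $\pi_a$, draw the lower tags independently and uniformly, and set $\nu(a,\pi_a(s))=\lambda(a,s)$ for all $a$ and $s$.

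Every function from $\mathcal D_{\rm yes}$ is monotone. In a function from $\mathcal D_{\rm no}$, every planted pair is violated.

We compare both distributions with $\mathcal D_0$. The first comparison is stated for any family of permutations and any tag alphabet $[M]$, since we will use it again for Lipschitz functions.

**Lemma 2.7.** *Suppose the answer to a query $x$ depends only on the tags at positions $(a,z)$ with $\|z-x\|\le(1-\delta)d_a$. Suppose also that, for all $x,y$, some $\pi_a$ $\delta$-links $x$ to $y$ with probability at most $p$. Then the acceptance probabilities of a deterministic $q$-query algorithm under $\mathcal D_0$ and $\mathcal D_{\rm no}$ differ by at most $q^2p$.*

*Proof.* Let a *transcript* record the queries, together with the values of all tags within the stated distances of them. The transcript determines the algorithm's decision.

Fix a transcript $T$ that is possible under $\mathcal D_0$, and let $|T|$ be the number of distinct tags it records. The algorithm produces $T$ exactly when those tags take the recorded values. So $\Pr_{\mathcal D_0}[T]=M^{-|T|}$.

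The queries of $T$ are fixed points. With probability at least $1-q^2p$, no $\pi_a$ $\delta$-links any of them to any of them, itself included. Condition on such a choice of permutations. Then $T$ never records both $\lambda(a,s)$ and $\nu(a,\pi_a(s))$. Moreover, distinct upper tags copy distinct lower tags, because each $\pi_a$ is a permutation. So the recorded tags are independent and uniform under $\mathcal D_{\rm no}$. It follows that
$$\Pr_{\mathcal D_{\rm no}}[T]\ge(1-q^2p)\Pr_{\mathcal D_0}[T].$$
This holds for every such $T$, so the two transcript distributions are within total variation distance $q^2p$. ∎

**Lemma 2.8.** *For a deterministic algorithm making $q\le n^D$ queries, the acceptance probabilities under $\mathcal D_0$ and $\mathcal D_{\rm yes}$ differ by at most $16n^{-D}$.*

*Proof.* Couple the distributions as in the definition of $\mathcal D_{\rm yes}$, and run the algorithm on the function from $\mathcal D_0$. At each query, uncover one at a time all tags within distance $2D$ that are still covered. In total we uncover at most $2q|\mathcal A|(n+1)^{2D}\le4n^{4D}$ tags. Each is uniform and independent of those uncovered earlier. So two of them are equal with probability at most $16n^{8D}/M=16n^{-D}$.

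Suppose they are all distinct. An upper tag on which an answer depends lies within distance $d_a/2$ of the query. A lower tag clashing with it would lie within distance $3d_a/2\le2D$ of the query, and would have been uncovered. So no such upper tag is replaced by $\bot$, and the algorithm runs identically on the two functions. ∎

### 2.3. Putting the pieces together

**Proof of Theorem 1.1.** Take $\sigma=1-\varepsilon$, $c_1=33000K$, and
$$r=\Big\lfloor\min\Big\{\frac{\log m}{11K\log n},\ \frac{\sigma\sqrt n}{8}\Big\}\Big\rfloor .$$
Then $r\ge3000$ and $n^{11D}\le m$. We pad the functions of §2.2 with constant output bits until there are exactly $m$.

Draw $f$ from $\mathcal D_{\rm no}$. If $g$ is monotone, then the set on which $g$ agrees with $f$ contains no violated pair of $f$, and hence no planted pair. By Lemma 2.5, with probability $1-o(1)$ every such set has fewer than $\sigma2^n$ points. In that case $f$ is $\varepsilon$-far.

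A tester therefore accepts with probability at least $2/3$ under $\mathcal D_{\rm yes}$, and at most $1/3+o(1)$ under $\mathcal D_{\rm no}$. Some fixing of its random bits preserves this gap. Suppose it makes $q\le n^{r/150}$ queries. By Lemma 2.7 with $\delta=1/3$, the bound (2.1), and Lemma 2.8, the gap is at most
$$q^2n^{-r/50}+16n^{-D}=o(1).$$
This is a contradiction. Hence $q>n^{r/150}\ge\min\{m,n^{\sqrt n}\}^{c_2}$ for a constant $c_2>0$.

The upper bounds are standard. Let $f$ be $\varepsilon$-far. Some output bit is $(\varepsilon/m)$-far, since otherwise we could repair the bits separately. A Boolean function at distance $\gamma$ from monotone violates at least a $\gamma/n$ fraction of the edges [GGLRS]. So the edge tester needs $O(mn/\varepsilon)$ queries.

For the other bound, take a maximal matching of violated pairs, and let $B$ be the set of unmatched points. The function
$$g(x)=\bigvee\{f(y):y\in B,\ y\preceq x\},$$
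with the empty join equal to $0^m$, is monotone and agrees with $f$ on $B$. So the matching has at least $\varepsilon2^{n-1}$ pairs. Some $\ell=O(\sqrt n)$ consecutive layers contain all but $\varepsilon2^n/4$ points. Thus at least $\varepsilon2^n/4$ matched pairs have length at most $\ell$. It suffices to pick $O(1/\varepsilon)$ random points and query everything within distance $\ell$ of them. This takes $n^{O(\sqrt n)}$ queries. ∎

### 2.4. Small cuts and Lipschitz functions

For an output $\pi$ of scatter$(d)$, let $C_\delta(\pi)$ be the set of points that $\pi$ $\delta$-links to themselves. A middle vertex of a path of length $\ell$ is within distance $(\ell+1)/2$ of both ends. Consequently,
$$\text{every path from }s\text{ to }\pi(s)\text{ of length at most }2(1-\delta)d-1\text{ meets }C_\delta(\pi).\tag{2.2}$$

Given $\eta\in(0,1)$, put $\delta=\eta/4$. Choose a constant integer $k_0$ with $e^{-\delta^2k_0/2}\le1/32$, and let $d=\lfloor n/2^{k_0}\rfloor=\Theta(n)$. Then $k\ge k_0$ in scatter$(d)$, so Lemma 2.2 gives
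$$\Pr[\pi\ \delta\text{-links }x\text{ to }y]\le8^{-d}\quad\text{for all }x,y,\qquad\text{and}\qquad\mathbf E|C_\delta(\pi)|\le8^{-d}2^n.\tag{2.3}$$

**Proof of Theorem 1.4.** By (2.3), some $\pi$ has $|C_\delta(\pi)|\le8^{-d}2^n$. Let $C=C_\delta(\pi)$. Since $(2-\eta)d\le2(1-\delta)d-1$, statement (2.2) shows that all the paths in question meet $C$. A routing has $2^n$ paths, and at most $n|C|$ edges touch $C$. So some vertex lies on at least $8^d$ paths, and some edge on at least $8^d/n$. ∎

**Proof of Theorem 1.2.** Use (2.3) with $\eta=1/2$, and let $X$ be the number of points $s$ with $s\prec\pi(s)$. By Proposition 2.1(b), $\mathbf E X=2^{-d}2^n$. Hence $\mathbf E[X-2^d|C_\delta(\pi)|]>0$, and we can fix $\pi$ with $X>2^d|C_\delta(\pi)|$.

Viewed as arcs, these $X$ pairs form an acyclic graph with in-degrees and out-degrees at most one. So at least $X/2$ of them form a matching. By (2.2), at most $n|C_\delta(\pi)|$ of its pairs can be joined by edge-disjoint directed paths. Thus $\mu(n)\le2n2^{-d}=2^{-\Omega(n)}$. A single pair can always be routed, so $\mu(n)\ge2^{-n}$.

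For $\mu_\alpha$, use the permutations $\pi_a$ with $\sigma=1-\alpha$ and $r=\lfloor\sigma\sqrt n/8\rfloor$. Let $C=\bigcup_aC_{1/3}(\pi_a)$. By (2.1) and Markov's inequality, $|C|\le2n^{-r/50}2^n$ with probability at least $1/2$. Fix an outcome for which both this bound and the conclusion of Lemma 2.5 hold.

A maximal matching of planted pairs leaves fewer than $\sigma2^n$ points uncovered, so it covers at least $\alpha2^n$ points. By (2.2), every directed path joining a planted pair meets $C$. Therefore
$$\mu_\alpha(n)\le\frac{n|C|}{\alpha2^{n-1}}=n^{-\Omega(\sqrt n)}.$$

Conversely, take any matching that covers at least $\alpha2^n$ points. Some $\ell=O(\sqrt n)$ consecutive layers contain all but $\alpha2^n/4$ points, so at least half the pairs have length at most $\ell$. Choose any directed path for each of these pairs. Two such paths can meet only if their sources are within distance $2\ell$. A greedy selection therefore keeps an $(n+1)^{-2\ell}$ fraction of them, pairwise disjoint. Thus $\mu_\alpha(n)\ge n^{-O(\sqrt n)}$. ∎

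**Proof of Theorem 1.3.** Use the single permutation $\pi$ of (2.3), with tags $\lambda(z),\nu(z)\in[m]$. Let $R=(1-\delta)d$ and $\phi_z(x)=\max\{0,R-\|x-z\|\}$. With $e_1,\dots,e_m$ the standard basis, define
$$f(x)=\sum_z\phi_z(x)\,\big(e_{\lambda(z)}-e_{\nu(z)}\big).$$
The value $f(x)$ depends only on tags within distance $R$ of $x$.

Under $\mathcal D_0$, all $2^{n+1}$ tags are distinct with probability $1-o(1)$. Each coordinate of $f$ is then $0$ or $\pm\phi_z$, so $f$ is $1$-Lipschitz.

Under $\mathcal D_{\rm no}$, the lower tags are distinct with probability $1-o(1)$. Coordinate $\lambda(s)$ of $f$ is then $\phi_s-\phi_{\pi(s)}$, which equals $R$ at $s$ and $-R$ at $\pi(s)$. Since $2R>(2-\eta)d$, no $(2-\eta)$-Lipschitz function agrees with $f$ at both $s$ and $\pi(s)$. Its agreement set $B$ is disjoint from $\pi(B)$, so $|B|\le2^{n-1}$.

A tester must therefore distinguish the two distributions with advantage $1/3-o(1)$. By Lemma 2.7 and (2.3), this needs $\Omega(8^{d/2})=2^{\Omega(n)}$ queries. ∎

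### 2.5. Proof of Lemma 2.2

Fix the injection $\iota$, so that $h(x)$ and $h(y)$ are fixed. For $I,J\subseteq[d]$, let $\mathcal E_{I,J}$ be the event that
$$\tau_{\rho_b(i),b}=h(x)_{i,b}+h(y)_{\rho_b(i),b}\qquad\text{for all }b\in[k]\text{ and all }i\in I\text{ with }\rho_b(i)\in J .$$
This event makes no reference to a witness $s$. That lets us take a union bound over sets of blocks rather than over the many possible witnesses.

**Claim 2.2.1.** *If $\pi$ $\delta$-links $x$ to $y$, then $\mathcal E_{I,J}$ holds for some $I,J$ with $|I|,|J|\ge\delta d$.*

*Proof.* Let $s$ be a witness. Let $I$ be the set of blocks on which $s$ agrees with $x$, and $J$ the set of blocks on which $\pi(s)$ agrees with $y$. The blocks are disjoint, and each of the two distances is at most $(1-\delta)d$. So $|I|,|J|\ge\delta d$.

If $i\in I$ and $j=\rho_b(i)\in J$, then Proposition 2.1(a) gives
$$h(y)_{j,b}=h(\pi(s))_{j,b}=h(s)_{i,b}+\tau_{j,b}=h(x)_{i,b}+\tau_{j,b}.\qquad∎$$

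**Claim 2.2.2.** *For all $I,J\subseteq[d]$, we have $\Pr[\mathcal E_{I,J}]\le e^{-k|I||J|/(2d)}$.*

*Proof.* Given $\rho_1,\dots,\rho_k$, the event prescribes $\sum_b|\rho_b(I)\cap J|$ distinct entries of $\tau$. The $\rho_b$ are independent, so
$$\Pr[\mathcal E_{I,J}]=\Big(\mathbf E\,2^{-|\rho(I)\cap J|}\Big)^k,$$
where $\rho$ is a uniform permutation of $[d]$.

Let $J'$ be a uniformly random subset of $J$. For fixed $\rho$, the quantity $2^{-|\rho(I)\cap J|}$ is the probability that $J'$ misses $\rho(I)$. For fixed $J'$, the set $\rho^{-1}(J')$ is a uniform set of size $|J'|$, and it misses $I$ with probability at most $(1-|I|/d)^{|J'|}$. Averaging over $J'$,
$$\mathbf E\,2^{-|\rho(I)\cap J|}\le\Big(1-\frac{|I|}{2d}\Big)^{|J|}\le e^{-|I||J|/(2d)}.\qquad∎$$

There are at most $4^d$ pairs $(I,J)$ with $|I|,|J|\ge\delta d$, and each of their events has probability at most $e^{-\delta^2kd/2}$. A union bound completes the proof of Lemma 2.2. ∎

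## 3. Conclusion

We have determined, up to the constant in the exponent, the cost of testing monotonicity of vector-valued functions and the worst case of shortest-path routing on the hypercube. We made no attempt to optimize these constants, and the exact power of $m$ in Theorem 1.1 remains open. Our routing bound stops at paths of twice the shortest length. Does some constant stretch always allow polynomial congestion? It would also be interesting to know whether Theorem 1.3 has an analogue for the $\ell_1$ or $\ell_2$ norm.
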